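# The first moment and non-vanishing of adjoint L-functions on GL(n)

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $n\ge3$ we prove an asymptotic formula with power saving for the twisted first moment of $L(\frac12,\pi,\mathrm{Ad})$, an $L$-function of degree $n^2-1$. The average is over cusp forms on $\mathrm{PGL}_n/\mathbb Q$ that are supercuspidal at one prime, in the depth and spectral aspects simultaneously. In the depth aspect the moment equals its main term plus finitely many secondary terms indexed by partitions of $n$. We deduce unconditionally that in every rank there are infinitely many cuspidal $\pi$ with $L(\frac12,\pi\times\tilde\pi)\ne0$.

## 1. Introduction

### 1.1. The problem and earlier work

For a cuspidal representation $\pi$ of $\mathrm{GL}_n$ over $\mathbb Q$, put
$$L(s,\pi,\mathrm{Ad})=L(s,\pi\times\tilde\pi)/\zeta(s).$$
This function is not known to be entire in general, but its central value is defined because $\zeta(\frac12)\neq0$. We ask whether this value is non-zero for some $\pi$ in every rank, and what its average is.

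For $n=2$ this is the symmetric square $L$-function, and both questions are well understood. After work of Lau, Khan and Sun, first moments in the weight aspect with arbitrary power saving were obtained by Liu [Liu] and by Balkanova and Frolenkov [BF]. Sugiyama and Tsuzuki [ST] treated Hilbert modular forms.

For general $n$, the best non-vanishing result we know is conditional. Yang [Ya] proved that *if* some number field $E$ of degree $n$ has $\zeta_E(\frac12)\ne0$, then some cuspidal $\pi$ on $\mathrm{GL}_n$ has $L(\frac12,\pi\times\tilde\pi)\ne0$. To our knowledge this hypothesis has not been established for all $n$.

We know of no asymptotic formula for a moment of $L(\frac12,\pi,\mathrm{Ad})$ for any $n\geq3$. The closest results are the twisted first moments of the degree 6 symmetric square on $\mathrm{GL}_3$, due to Blomer and Comtat [BC] in the level aspect and Linn [Lin] in the spectral aspect. Rankin–Selberg moments in arbitrary rank, such as [DJN], keep one of the two factors fixed.

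### 1.2. Results

Fix $n\ge3$, and put $\nu=\binom n2$ and $d=\nu+n-1$. Call a prime power $q=p^c$ *admissible* if $c>n$ and $(c,n)=1$. Let $\mathcal F(q)$ be the set of cuspidal representations $\pi$ of $\mathrm{PGL}_n(\mathbb A)$ that are spherical at all places $v\ne p$, including $\infty$, and supercuspidal of conductor $q$ at $p$. Put
$$C=p^{(n-1)(c+1)},\qquad \mathcal V(q)=(p-1)\,p^{(n+1)(c-1)/2-\lfloor c/n\rfloor}\asymp_p q^{d/n}.$$
We will see that $C$ is the conductor of the adjoint $L$-function. The number $\mathcal V(q)$ measures the size of the family.

Let $\mu_\pi\in\{\mu\in\mathbb C^n:\sum\mu_a=0\}$ be the archimedean parameter of $\pi$. Its coordinates satisfy $|\Re\mu_a|<\frac12$. With $\Gamma_{\mathbb R}(s)=\pi^{-s/2}\Gamma(s/2)$ and $\xi(s)=\Gamma_{\mathbb R}(s)\zeta(s)$, write
$$L_\infty(s,\mu)=\Gamma_{\mathbb R}(s)^{-1}\prod_{a,b}\Gamma_{\mathbb R}(s+\mu_a-\mu_b),\qquad \Lambda(s,\pi)=L_\infty(s,\mu_\pi)L(s,\pi,\mathrm{Ad}).$$

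Fix a symmetric Paley–Wiener function $h(\mu)$, that is, the Fourier–Laplace transform of a smooth compactly supported symmetric function. Let $T\ge1$.

Let $\mathbf m\in\mathbb N^{n-1}$, with $m=m_1\cdots m_{n-1}$ prime to $p$. For a prime $\ell\neq p$, let $\chi_\ell$ be the irreducible character of $\mathrm{SL}_n(\mathbb C)$ whose highest weight has coordinates $v_\ell(m_i)$ in the fundamental weights. Evaluating at the Satake parameters of $\pi$ and multiplying over $\ell$ gives the normalised Fourier coefficient $\chi_{\mathbf m}(\pi)$. Our moment is
$$\mathcal M_q(s)=\frac1{\mathcal V(q)}\sum_{\pi\in\mathcal F(q)}h(\mu_\pi/T)\,\chi_{\mathbf m}(\pi)\,\frac{\Lambda(s,\pi)}{\Lambda(1,\pi)}.$$

Its diagonal term is $\mathcal D(s)=\mathcal Z(s)H(s)$, where
$$\mathcal Z(s)=\prod_{\ell\ne p}\int_{\mathrm{SU}(n)}\frac{\chi_\ell(x)\,dx}{\det(1-\ell^{-s}\mathrm{Ad}\,x)},\qquad H(s)=\int_{\Re\mu=0}h(\mu/T)\frac{L_\infty(s,\mu)}{L_\infty(1,\mu)}\,d_{\rm Pl}\mu .$$
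Here $dx$ is the Haar probability measure. The Plancherel measure $d_{\rm Pl}\mu$ has density $c_n\prod_{a<b}|\mu_a-\mu_b|\tanh(\frac\pi2|\mu_a-\mu_b|)$, with a constant $c_n>0$ fixed in §3.

By the theorems of Molien and Chevalley, the Euler factor at $\ell\nmid m$ is $\prod_{i=2}^n(1-\ell^{-is})^{-1}$. Hence $\mathcal Z(s)$ is $\prod_{i=2}^n\zeta(is)(1-p^{-is})$ times a function that is holomorphic and locally $O(m^{n+1})$ in $\sigma=\Re s>0$. Stirling's formula gives
$$H(s)\ll T^{d-\nu(1-\sigma)}\tag{1}$$
locally uniformly in the same half-plane. Put
$$\mathcal E_q(s)=\mathcal M_q(s)-\mathcal D(s)-C^{1/2-s}\mathcal D(1-s).$$
The poles of the last two terms at $s=\frac12$ cancel.

**Theorem 1.** *There are constants $A=A(n)$ and $B=B(n,h)$ such that, for admissible $q$ with $q^{1/n}\ge Bpm$,*
$$\xi(s)\mathcal E_q(s)\ll_{n,h,\varepsilon}(pm)^A\,T^{d-\nu(1-\sigma)}\,(q^{1/n}T)^{-\frac{n-2}2+\varepsilon}.$$
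*This holds uniformly on compact subsets of $\frac12\le\sigma<1$ that avoid the points $1-1/i$, $3\le i\le n$. In particular, with $\mathcal G(s)=\mathcal D(s)/\zeta(2s)$ and Euler's constant $\gamma_0$,*
$$\mathcal M_q(\tfrac12)=(\tfrac12\log C+2\gamma_0)\,\mathcal G(\tfrac12)+\mathcal G'(\tfrac12)+O\Big((pm)^AT^{d-\nu/2}(q^{1/n}T)^{-\frac{n-2}2+\varepsilon}\Big).$$

If $m=1$ and $h\not\equiv0$ is non-negative on $\Re\mu=0$, the main term has order $T^{d-\nu/2}\log(qT)$ for large $qT$.

For a partition $\lambda$ of $n$ with transpose $\lambda'$, put
$$\alpha(\lambda)=\sum_i\binom{\lambda_i}2,\qquad \eta(\lambda)=\nu-\alpha(\lambda)-\alpha(\lambda').$$

**Theorem 2.** *Fix $p,h,T,\mathbf m$ and the class of $c$ modulo $n$. There are polynomials $P_e$ such that, whenever $q^{1/n}\ge Bpm$,*
$$\mathcal E_q(\tfrac12)=\sum_e q^{-e/(2n)}P_e(\log q).$$
*Here $e$ runs over the positive values of $\eta$, and $\deg P_e<\#\{\lambda:\eta(\lambda)=e\}$.*

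For $n=3$, for example, $\mathcal M_q(\frac12)$ is exactly a linear combination of $\log q$, $1$ and $q^{-1/6}$.

**Theorem 3.** *Let $n\ge3$.*

*(a) For all but finitely many admissible $q$, infinitely many $\pi\in\mathcal F(q)$ have $L(\frac12,\pi,\mathrm{Ad})\ne0$.*

*(b) Fix $p$ and $R,\varepsilon>0$. For large admissible $q=p^c$,*
$$\sum_{\substack{\pi\in\mathcal F(q)\\ L(1/2,\pi,\mathrm{Ad})\ne0}}\frac{(1+|\mu_\pi|)^{-R}}{L(1,\pi,\mathrm{Ad})}\gg\mathcal V(q)\,C^{-1/4-\varepsilon}.$$
*For small $\varepsilon$ the right side exceeds $\mathcal V(q)^{1/2}$.*

*(c) For every $s_0$ with $0<\Re s_0<1$, there are infinitely many cuspidal $\pi$ on $\mathrm{PGL}_n$ such that $s_0$ is not a zero of $L(s,\pi,\mathrm{Ad})$.*

In particular, over $\mathbb Q$ the conclusion of Yang's theorem holds without its hypothesis.

Our method needs the supercuspidal component, so it does not treat level one. For fixed $T$ and $p\to\infty$, Theorem 1 is an asymptotic formula only when $c$ is large in terms of $n$. We do not compute the polynomials $P_e$.

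### 1.3. Method

We start from the idea of Liu [Liu], which is closely related to the work of Zagier [Za] and Jacquet and Zagier [JZ]. Liu writes the symmetric square as a Rankin–Selberg convolution divided by $\zeta$, and applies the trace formula only to the convolution. The geometric side then regroups according to the polynomials $x^2-tx+1$. Finitely many of these matter, and they produce secondary main terms in place of an error term.

We do the same on $\mathrm{GL}_n$, where only the polynomial $(x-1)^n$ survives in our range. The difficulty is that its contribution is a sum of divergent integrals over orbits of pairs (nilpotent matrix, vector).

The new step is to avoid evaluating these integrals. Their regularised sum is an equivariant $p$-adic distribution, and replacing $c$ by $c+n$ dilates the test function. We determine the possible eigenvalues of dilation, which gives a *linear recurrence* for the moment. One coefficient of its solution can be read off for large $s$, and a second follows from the functional equation. All remaining terms are smaller by a power.

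**Notation.** Let $G=\mathrm{GL}_n$, with centre $Z$ and upper unipotent subgroup $N$. Put $\bar G=G/Z$ and $[\bar G]=\bar G(\mathbb Q)\backslash\bar G(\mathbb A)$. Vectors are rows. The standard character $\psi$ of $\mathbb A/\mathbb Q$ gives the character $\psi(u)=\psi(\sum u_{a,a+1})$ of $N(\mathbb A)$. At each prime, the integral points of $G$, $Z$ and $N$ have volume one. The letter $A$ denotes a constant depending only on $n$, which may change between occurrences.

Let $\Phi^0=\prod\Phi_v^0$ be the product of $e^{-\pi|x|^2}$ and the indicator function of $\hat{\mathbb Z}^n$. For a function $\omega$ on $N(\mathbb Q_v)\backslash G(\mathbb Q_v)$, put
$$\Psi_v(s,\omega)=\int_{N(\mathbb Q_v)\backslash G(\mathbb Q_v)}\omega(g)\,\Phi^0_v(e_ng)\,|\det g|^s\,dg.$$
We write $\Psi$ for the adelic integral.

## 2. The family at p

In this section all groups are over $\mathbb Q_p$, and $j=c-n$.

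Define the level of a vector by $\mathrm{lev}(x)=\min_a(nv_p(x_a)+a-1)$. Let $\mathfrak P^k$ be the lattice of matrices that raise all levels by at least $k$. Its dual for $\psi(\operatorname{tr}XY)$ is $\mathfrak P^{1-n-k}$.

Let $U^0$ be the Iwahori subgroup, which consists of the level-preserving matrices, and let $U^k=1+\mathfrak P^k$ for $k\ge1$. Define $\Pi$ by $e_a\Pi=e_{a+1}$ for $a<n$ and $e_n\Pi=pe_1$. It raises levels by one. Put $\mathfrak K=\Pi^{\mathbb Z}U^0$.

For $\beta\in\Pi^{-c}U^0$, call $\psi_\beta(1+X)=\psi(\operatorname{tr}\beta X)$ a *generic* character of $U^j$. There are $(p-1)^n$ of these. They are trivial on $U^{j+1}\supset Z\cap U^j$, so we extend them to $ZU^j$ trivially on $Z$.

We use the following standard results [Ca, Bu, BK].

* An irreducible smooth representation of $G$ contains a generic character if and only if it is supercuspidal of conductor $p^c$.
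* These representations are exactly the compact inductions of the irreducible representations $\tau$ of $\mathfrak K$ that contain a generic character. The sum of the generic eigenspaces in the induced representation is $\tau$.
* Each such $\tau$ has dimension $\Delta=(p-1)^{n-1}p^{(n-1)(j-1)/2}$.

For the dimension, recall that $\tau$ is induced from $\mathbb Q_p[\beta]^\times U^{\lceil j/2\rceil}$, which has index $(p-1)^{n-1}p^{(n-1)(\lceil j/2\rceil-1)}$ in $\mathfrak K$. The inducing representation has dimension $1$ for odd $j$ and $p^{(n-1)/2}$ for even $j$.

If $\chi$ is unramified and $\pi_p\otimes\chi\cong\pi_p$, then central characters and $\varepsilon$-factors give $\chi^n=\chi^c=1$, so $\chi=1$. Hence $L(s,\pi_p\times\tilde\pi_p)=\zeta_p(s)$ by [JPSS].

Define the function
$$f_p=\operatorname{vol}(ZU^j/Z)^{-1}\sum_{\psi_\beta\ \mathrm{generic}}\overline{\psi_\beta},$$
extended by zero outside $ZU^j$. It acts as the projection onto $\tau$. It is a combination of the conjugate characters of the $\tau$'s, hence a finite sum of supercuspidal matrix coefficients.

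Let $g_c$ be the monomial matrix whose $a$-th row is $e_1\Pi^{(a-n)c}$. Comparing levels, and using $\sum_{i=0}^{n-1}\lfloor-ic/n\rfloor=-\frac12(n-1)(c+1)$, gives
$$g_c\mathfrak P^kg_c^{-1}=\{Y:\ n\,v_p(Y_{ab})\ge k+(a-b)c\},\qquad|\det g_c|=C^{1/2}.\tag2$$
In particular $N(\mathbb Z_p)\subset g_cU^jg_c^{-1}$. The next lemma is a variant of a known support property of Whittaker functions; compare [PS].

**Lemma 4.** *Suppose that a generic character satisfies $\psi_\beta(g^{-1}ug)=\psi(u)$ for all $u\in N\cap gU^jg^{-1}$. Then $g\in Ng_c\mathfrak K$.*

*Proof.* Let $Y_0$ have ones on the subdiagonal and zeros elsewhere. Let $\mathfrak n\subset\mathfrak b$ be the strictly upper triangular and the upper triangular matrices. The hypothesis says that
$$g\beta g^{-1}-Y_0\in(\mathfrak n\cap g\mathfrak P^jg^{-1})^\perp=\mathfrak b+g\mathfrak P^{1-c}g^{-1}.$$
So $Y=g\beta'g^{-1}$ lies in $Y_0+\mathfrak b$ for some $\beta'\in\Pi^{-c}U^0$.

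The matrix $u$ with rows $e_nY^{n-a}$ lies in $N$, and $ug$ has rows $e_ng\,\beta'^{\,n-a}$. If $k=\mathrm{lev}(e_ng)$, these rows have the same levels as those of $g_c\Pi^k$. The levels are distinct modulo $n$, so $\mathrm{lev}(xug)=\mathrm{lev}(xg_c\Pi^k)$ for every vector $x$. Thus $ug\in g_c\Pi^kU^0$. ∎

On $Ng_cU^0\Pi^k$ we have $|\det g|=C^{1/2}p^{-k}$, and $e_ng$ is integral exactly when $k\ge0$. So if $\omega$ is a function on $N\backslash G/\mathfrak K$ supported on $Ng_c\mathfrak K$, then
$$\Psi_p(s,\omega)=\omega(g_c)\operatorname{vol}(N\backslash Ng_cU^0)\,C^{s/2}\zeta_p(s).\tag3$$
By Lemma 4 this applies to $\omega_p^0(g)=\int_Nf_p(g^{-1}ug)\psi(u)\,du$. It also applies to $\sum|W|^2$, where $W$ runs over the Whittaker functions of an orthonormal basis of $\tau$.

**Lemma 5.** *We have*
$$\Psi_p(s,\omega^0_p)=\Delta\mathcal V(q)\,C^{(s-1)/2}\zeta_p(s),\qquad f_p(1)=\Delta\mathcal V(q)\prod_{i=2}^n(1-p^{-i}).$$

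*Proof.* Put $i_1=[ZU^0:ZU^j]=(p-1)^{n-1}p^{n(j-1)-\lfloor j/n\rfloor}$. Then $\Delta\mathcal V(q)=(p-1)p^di_1$. Since $U^0$ has index $\prod_{i=1}^n\frac{p^i-1}{p-1}$ in $G(\mathbb Z_p)$, the second formula follows.

By (2), the index $i_2=[N\cap g_cU^0g_c^{-1}:N\cap g_cU^jg_c^{-1}]$ is $p$ to the power
$$\sum_{i=1}^{n-1}(n-i)\big(\lfloor ij/n\rfloor-\lfloor(i-1)j/n\rfloor\big)=\tfrac12(n-1)(j-1).$$
Thus $i_2=p^{-d}C^{1/2}$.

Again by (2), we may represent each generic character by a $\beta$ for which $g_c\beta g_c^{-1}$ has units on the subdiagonal, $p^{-c}$ times a unit at $(1,n)$, and zeros elsewhere. The hypothesis of Lemma 4 holds at $g_c$ exactly when the subdiagonal entries are $1$ modulo $p$. This leaves $p-1$ characters. So (3) equals $(p-1)i_1i_2^{-1}C^{s/2}\zeta_p(s)$, as claimed. ∎

## 3. The spectral side and the diagonal

Let $f_\infty$ be the bi-$\mathrm O(n)$-invariant function on $\bar G(\mathbb R)$ that acts on spherical vectors by $h(\mu/T)$. By the spherical Paley–Wiener theorem and inversion formula [He, Ch. IV], it is supported within distance $O(1/T)$ of $\mathrm{PO}(n)$, and its derivatives of order $L$ are $O_L(T^{d+L})$.

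For $\ell\ne p$, let $f_\ell$ be the spherical function with Satake transform $\chi_\ell$. It is supported where $\|g\|_\ell\|g^{-1}\|_\ell\le|m|_\ell^{-1}$, and $|f_\ell|\le\chi_\ell(1)\le|m|_\ell^{-n}$.

Put $f=\prod_vf_v$. Because of the factor $f_p$, convolution by $f$ has cuspidal image. Therefore
$$\mathsf K(x,y):=\sum_{\gamma\in\bar G(\mathbb Q)}f(x^{-1}\gamma y)=\sum_{\pi\in\mathcal F(q)}h(\mu_\pi/T)\chi_{\mathbf m}(\pi)\sum_{\phi\in\mathcal B_\pi}\phi(x)\overline{\phi(y)}.$$
Here $\mathcal B_\pi$ is an orthonormal basis of the $\Delta$-dimensional space of vectors that lie in $\tau$ at $p$ and are spherical elsewhere. By the standard estimates for cusp forms, the sum of absolute values on the right is rapidly decreasing.

For a Schwartz function $\Phi$ on $\mathbb A^n$, let
$$E(x,\Phi,s)=|\det x|^s\int_{\mathbb Q^\times\backslash\mathbb A^\times}\sum_{0\neq v\in\mathbb Q^n}\Phi(tvx)|t|^{ns}\,d^\times t,$$
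and write $E(x,s)$ when $\Phi=\Phi^0$. We recall its properties from [JS]. It is holomorphic apart from simple poles at $0$ and $1$, and has moderate growth locally uniformly in $s$. The residue of $E(x,s)$ at $1$ is a constant $r_0>0$, and $E(x,s)=E({}^tx^{-1},1-s)$. For a cusp form $\phi$ with Whittaker function $W_\phi$,
$$\int_{[\bar G]}|\phi(x)|^2E(x,s)\,dx=\Psi(s,|W_\phi|^2)\qquad(\sigma>1).\tag4$$

**Proposition 6.** *The integral $I_q(s)=\int_{[\bar G]}\mathsf K(x,x)E(x,s)\,dx$ satisfies*
$$I_q(s)=r_0\Delta\mathcal V(q)\,C^{(s-1)/2}\xi(s)\mathcal M_q(s),\qquad I_q(s)=I_q(1-s).$$

*Proof.* Sum (4) over $\mathcal B_\pi$. Use the unramified computation [JS], Stade's archimedean formula [St], and (3). The result is a constant multiple of $C^{s/2}\xi(s)\Lambda(s,\pi)$. Its residue at $s=1$ is $r_0\Delta$, so
$$\sum_{\phi\in\mathcal B_\pi}\int_{[\bar G]}|\phi(x)|^2E(x,s)\,dx=r_0\Delta\,C^{(s-1)/2}\xi(s)\frac{\Lambda(s,\pi)}{\Lambda(1,\pi)}.\tag5$$
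This gives the first identity.

Let $w$ be the antidiagonal permutation matrix. The involution $x\mapsto w\,{}^tx^{-1}w$ preserves $f_p$ and the maximal compact subgroups. It therefore carries $\mathcal B_\pi$ to a choice of $\mathcal B_{\tilde\pi}$. It also exchanges $E(x,s)$ and $E(x,1-s)$. Since $\Lambda(s,\tilde\pi)=\Lambda(s,\pi)$, the function (5) is invariant under $s\mapsto1-s$. ∎

This functional equation also identifies $C$ as the conductor.

**Proposition 7.** *Fix $p,h,T,\mathbf m$ and a sufficiently large real $s$. Then $\mathcal M_q(s)\to\mathcal D(s)$ as $c\to\infty$.*

*Proof.* By (4), $I_q(s)=\Psi(s,\omega)$, where
$$\omega(g)=\iint_{(N(\mathbb Q)\backslash N(\mathbb A))^2}\mathsf K(u_1g,u_2g)\,\psi(u_1^{-1}u_2)\,du_1du_2.$$
The terms $\gamma\in N(\mathbb Q)$ contribute $\omega^0=\prod_v\omega^0_v$, with $\omega_v^0(g)=\int_{N(\mathbb Q_v)}f_v(g^{-1}ug)\psi(u)\,du$.

*The diagonal.* Let $\ell\ne p$. For $x\in\mathrm{SU}(n)$, let $W_x$ be the spherical Whittaker function with $W_x(1)=1$. Then
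$$\int_{N(\mathbb Q_\ell)}f_\ell(g_1^{-1}ug_2)\psi(u)\,du=\int_{\mathrm{SU}(n)}\chi_\ell(x)W_x(g_1)\overline{W_x(g_2)}\,dx.$$
Indeed, take $\chi_\ell=1$ and dominant diagonal $g_1,g_2$. The left side is the Borel modulus of $g_1$ if $g_1\in g_2ZG(\mathbb Z_\ell)$, and zero otherwise. So is the right side, by Shintani's formula and Schur orthogonality. The general case follows by applying the Hecke operator in $g_1$. Hence $\Psi_\ell(s,\omega_\ell^0)$ is $\zeta_\ell(s)$ times the $\ell$-factor of $\mathcal Z(s)$.

At infinity, let $W_\mu$ be the spherical Jacquet integral. The Whittaker–Plancherel theorem [Wa, Ch. 15] and [St] give, up to positive constants depending only on $n$,
$$\omega_\infty^0=\int h(\mu/T)|W_\mu|^2\,d_{\rm Pl}\mu,\qquad\Psi_\infty(s,|W_\mu|^2)=\Gamma_{\mathbb R}(s)\frac{L_\infty(s,\mu)}{L_\infty(1,\mu)}.$$
We fix $c_n$ so that $\Psi_\infty(s,\omega^0_\infty)=r_0\Gamma_{\mathbb R}(s)H(s)$. With Lemma 5 we obtain
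$$\Psi(s,\omega^0)=r_0\Delta\mathcal V(q)\,C^{(s-1)/2}\xi(s)\mathcal D(s).\tag6$$

*The remainder.* Apply (3) at $p$ and the Iwasawa decomposition elsewhere, and integrate out the centre. We are left with elements $g$ of the following form. At $p$ the component is $g_c$. At the other places it is diagonal with last entry $1$. The consecutive ratios of its entries are $y_1,\dots,y_{n-1}>0$ at infinity, and positive integers $r_1,\dots,r_{n-1}$ prime to $p$ at the finite places. Put $\|g\|=\prod r_i\max(y_i,y_i^{-1})$. Then
$$\Psi(s,\omega-\omega^0)\ll C^{s/2}q^A\sum_r\int|\omega-\omega^0|(g)\,\|g\|^A\prod_i(y_i/r_i)^{is}\,d^\times y.\tag7$$

Take $u_1,u_2$ bounded at infinity and integral at all primes, and suppose $f(g^{-1}u_1^{-1}\gamma u_2g)\neq0$. Then
$$\prod_{v\ne p}\frac{\max_{a,b}|\gamma_{ab}|_v^n}{|\det\gamma|_v}\ll\|g\|^A,\qquad\gamma\in Z(\mathbb Q_p)\,g_cU^jg_c^{-1}.\tag8$$
By (2), the rational numbers $\gamma_{ab}^n/\det\gamma$ for $a>b$, and $(\gamma_{aa}-\gamma_{bb})^n/\det\gamma$, have $p$-adic absolute value at most $p^{-j}$. By the product formula they vanish if $q$ is large and $\|g\|\le q^\delta$, for some $\delta=\delta(n)>0$. In that range $\gamma\in ZN(\mathbb Q)$, and so $\omega(g)=\omega^0(g)$.

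In general, (8) bounds the projective height of $\gamma$, so only $O((q\|g\|)^A)$ elements $\gamma$ contribute. Differentiating the kernel in its first variable along the $i$-th simple root vector multiplies $\omega(g)$ and $\omega^0(g)$ by $2\pi\sqrt{-1}\,y_i$. On the geometric side it only replaces $f_\infty$ by a derivative. Therefore, for every $L$,
$$|\omega(g)|+|\omega^0(g)|\ll_L(q\|g\|)^A(1+\max y_i)^{-L}.$$
Taking $L\ge n^2s$ shows that (7) is $O(C^{s/2}q^{A+\delta(A-s)})$. For large $s$ this is $o(C^{(s-1)/2})$. Now compare (6) with Proposition 6. ∎

## 4. Reduction to the nilpotent cone

Let $\mathcal N\subset M_n$ be the nilpotent cone, and let $\ell_0$ be the least prime different from $p$. We consider factorisable $F\in C_c^\infty(M_n(\mathbb A))$ with $F_{\ell_0}$ invariant under conjugation by $G(\mathbb Z_{\ell_0})$. Put
$$\theta_F(x)=\sum_{X\in\mathcal N(\mathbb Q)}F(x^{-1}Xx).$$
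Let $\nabla$ be dilation at $p$ alone: it replaces $F_p(X)$ by $F_p(X/p)$.

We say that $F$ has *size* $M\in\mathbb N$ if both of the following hold.

* $F_\infty$ is supported in $\|X\|\le M$, and its derivatives of each order $L\geq0$ are $O_L(M^L)$.
* The finite part of $F$ is bounded by $M$, supported in $M^{-1}M_n(\hat{\mathbb Z})$, and invariant under translation by $M\cdot M_n(\hat{\mathbb Z})$.

Write $c=c_0+nk$ with $n<c_0<2n$, and define the integer $t$ by $p^t\le T<p^{t+1}$.

**Lemma 8.** *There is a function $F$ of size $O((pm)^A)$, independent of $k$, such that for $q^{1/n}\ge Bpm$,*
$$\mathsf K(x,x)=f_p(1)\,T^d\,\theta_{\nabla^{k+t}F}(x).$$

*Proof.* Suppose $f(x^{-1}\gamma x)\ne0$. The eigenvalues of $\mathrm{Ad}(\gamma)-1$ have absolute value $O(1)$ at infinity, at most $|m|_\ell^{-1}$ at $\ell\neq p$, and at most $p^{-j/n}=p\,q^{-1/n}$ at $p$. Their elementary symmetric functions are rational, so they vanish by the product formula if $B$ is large. Thus $\gamma$ is a scalar times a unipotent matrix, and the scalar is $\operatorname{tr}\gamma/n\in\mathbb Q$. Since $\mathcal N(\mathbb Q)$ is stable under rational scalars,
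$$\mathsf K(x,x)=\sum_{X\in\mathcal N(\mathbb Q)}f(1+p^{-t}x^{-1}Xx).$$

It remains to choose the local factors of $F$.

At $p$, a nilpotent $X$ satisfies $1+X\in ZU^j$ only if $X\in\mathfrak P^j$, as one sees from the eigenvalues. Let $F_p(X)$ be the function $1_{\mathfrak P^j}(X)f_p(1+X)/f_p(1)$ for $c=c_0$. The corresponding function for $c_0+nk$ is $F_p(p^{-k}X)$.

For $\ell\nmid pm$, take the indicator function of $M_n(\mathbb Z_\ell)$. For $\ell\mid m$, take $f_\ell(1+p^{-t}X)$ restricted to the set where $\det(1+p^{-t}X)$ is a unit. This function is supported in $m^{-1}M_n(\mathbb Z_\ell)$ and invariant under $m^2M_n(\mathbb Z_\ell)$.

At infinity, let $Y$ be nilpotent with $f_\infty(1+Y)\ne0$. The singular values $e^{x_a}$ of $1+Y$ satisfy $\sum x_a=0$ and $x_a\ll1/T$. In the Hilbert–Schmidt norm,
$$n+\|Y\|^2=\|1+Y\|^2=\sum e^{2x_a}=n+O(T^{-2}),$$
so $\|Y\|\ll1/T$. We may therefore take
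$$F_\infty(X)=T^{-d}f_\infty(1+p^{-t}X)\,\phi_1(\det(1+p^{-t}X))\,\phi_2(X).$$
Here $\phi_1\in C_c^\infty(\mathbb R_{>0})$ and $\phi_2\in C_c^\infty(M_n(\mathbb R))$ are fixed, with $\phi_1(1)=1$ and $\phi_2=1$ on a large ball. The derivatives of $F_\infty$ of order $L$ are $O_L(p^L)$. ∎

For general $F$, the integral of $\theta_FE$ diverges. We regularise it with a Hecke operator, a device borrowed from the regularised Siegel–Weil formula [KR, Ic].

Let $z$ be the spherical function on $\bar G(\mathbb Q_{\ell_0})$ with Satake transform
$$\prod_{\emptyset\ne I\subsetneq\{1,\dots,n\}}\Big(\prod_{a\in I}t_a-\ell_0^{-|I|(n-|I|)/2}\Big),\qquad t_1\cdots t_n=1.$$
Passing to complements shows that $z(g^{-1})=z(g)$. We let $z$ act by right convolution.

Assume from now on that $\Phi_{\ell_0}=\Phi^0_{\ell_0}$. Then $zE=\hat z(s)E$ for an entire function $\hat z$. Up to constant factors, the Satake parameters of $E$ are $\ell_0^{-s}$, taken $n-1$ times, and $\ell_0^{(n-1)s}$. No proper non-empty subproduct is constant in $s$, so $\hat z\not\equiv0$. Define
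$$J_s(F,\Phi)=\hat z(s)^{-1}\int_{[\bar G]}(z\theta_F)(x)\,E(x,\Phi,s)\,dx.$$

**Lemma 9.** *The function $z\theta_F$ is rapidly decreasing, so $J_s$ is meromorphic in $s$. If $\theta_F$ is itself rapidly decreasing, then $J_s=\int\theta_FE$. If $F$ has size $M$, then $J_s(F,\Phi^0)\ll M^A$ on compact subsets of $0<\sigma<1$ that avoid the zeros of $\hat z$.*

*Proof.* For $1\le r<n$, let $P_r$ be the standard parabolic subgroup of type $(r,n-r)$, with Lie algebra $\mathfrak m_r\oplus\mathfrak n_r$ and modulus $\delta_r$. Put
$$\theta_{F,r}(x)=\sum_{X\in(\mathcal N\cap\mathfrak m_r)(\mathbb Q)}\int_{\mathfrak n_r(\mathbb A)}F(x^{-1}(X+U)x)\,dU.$$
This function is left invariant under the unipotent radical of $P_r$. It transforms by $\delta_r$ under the centre of the Levi subgroup.

Restrict it to the Levi subgroup at $\ell_0$ and multiply by $\delta_r^{-1/2}$. Then $z$ acts through the inclusion of $S_n$-invariant Laurent polynomials into $S_r\times S_{n-r}$-invariant ones. In the larger algebra, $z$ is divisible by $t_1\cdots t_r-\ell_0^{-r(n-r)/2}$. The element $t_1\cdots t_r$ is translation by $\mathrm{diag}(\ell_01_r,1_{n-r})$, which acts by the scalar $\delta_r^{1/2}=\ell_0^{-r(n-r)/2}$. Hence $z\theta_{F,r}=0$.

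By reduction theory, every point of $[\bar G]$ has the form $yg$, where $g$ lies in a fixed compact set and $y=\mathrm{diag}(y_1\ge\dots\ge y_n>0)$ is real. Choose $r$ for which $Y=y_r/y_{r+1}$ is largest. Conjugating $F$ by an element of a fixed compact set changes its size by a bounded factor. Counting lattice points gives $\theta_F(y)\ll(MY)^A$.

If $Y>M^2$, only matrices in $\mathfrak m_r\oplus\mathfrak n_r$ contribute to $\theta_F(y)$. Such a matrix $X+U$ is nilpotent exactly when $X$ is. Apply Poisson summation in $U$ on each coset of $M\mathfrak n_r(\mathbb Z)$. The zero frequency gives $\theta_{F,r}(y)$. The other frequencies have length at least $1/M$, while the $U$-derivatives of order $L$ are $O_L((M/Y)^L)$. Integration by parts gives
$$\theta_F(y)-\theta_{F,r}(y)\ll_L(MY)^A(M^2/Y)^L.$$
Since $z\theta_{F,r}=0$, the same bound holds for $z\theta_F(yg)$. For $Y\ll M^2$ it follows from the trivial bound. This proves rapid decay.

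In the critical strip $E(yg,s)\ll Y^A$, so choosing $L$ in terms of $n$ proves the bound for $J_s$. If $\theta_F$ is rapidly decreasing, we may move $z$ onto $E$, which proves the remaining assertion. ∎

## 5. The recurrence

For a partition $\lambda$ of $n$, put
$$\kappa_\lambda(s)=\nu-(1-s)\,\alpha(\lambda)-s\,\alpha(\lambda').$$
Let $S$ be the shift operator on sequences.

**Proposition 10.** *The sequence $i\mapsto J_s(\nabla^iF,\Phi^0)$ is annihilated by*
$$\prod_{\lambda\vdash n}\big(S-p^{-\kappa_\lambda(s)}\big).$$

*Proof.* By meromorphy we may assume that $\hat z(s)\neq0$ and $s\notin\mathbb Q+\frac{2\pi\sqrt{-1}}{\log p}\mathbb Q$. We work over $\mathbb Q_p$.

The group $G$ acts on $\mathcal X=\mathcal N\times\mathbb Q_p^n$ by $(X,v)g=(g^{-1}Xg,vg)$. Fix all data away from $p$. Then $J_s$ is bilinear in $F_p|_{\mathcal N}$ and $\Phi_p$, so it defines a linear form $D$ on $C_c^\infty(\mathcal X)$. Substituting $x\mapsto xg$ in the definition of $J_s$ gives
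$$D(\varphi(\cdot\,g))=|\det g|^{-s}D(\varphi).\tag9$$
We show that every such form is annihilated by $\prod_\lambda(\nabla-p^{-\kappa_\lambda(s)})$.

*Step 1: the orbits.* The orbits on $\mathcal X$ were classified by Achar and Henderson [AH] and by Travkin. The description by Frobenius coordinates appears in [BB]. We derive what we need directly.

Given $(X,v)$, decompose $\mathbb Q_p^n$ into Jordan blocks $V_i$ of dimension $n_i$. Choose bases $e_{i,r}$, $-b_i\le r\le a_i$, with $a_i,b_i\geq0$, such that $e_{i,r}X=e_{i,r+1}$ and the $i$-th component of $v$ is $0$ or $e_{i,0}$. Here $e_{i,r}=0$ for $r>a_i$. This shows that there are finitely many orbits.

Give $e_{i,r}$ degree $r$, and let $g_0$ act by $p^r$ in degree $r$. Then $(X,v)g_0=(pX,v)$, so each orbit is stable under dilation.

Suppose that some component of $v$ is zero. Scaling that block by $p$ gives an element of the stabiliser with $|\det|\ne1$. A non-zero form satisfying (9) on the orbit exists only if $|\det|^s$ agrees on the stabiliser with a modular character [BZ, §1]. Modular characters here take values in $p^{\mathbb Z}$, so our choice of $s$ excludes this.

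Suppose that all components are non-zero, and that $a_i\ge a_l$ and $b_i\le b_l$ for some $i\ne l$. The map $Y:V_i\to V_l$ given by $e_{i,r}\mapsto e_{l,r}$ commutes with $X$. The vector $v(1-Y)$ has zero $l$-th component, so this orbit is also excluded.

For the remaining orbits, $v=\sum e_{i,0}$ and, after reordering,
$$a_1>a_2>\cdots\ge0,\qquad b_1>b_2>\cdots\ge0.$$
These are the Frobenius coordinates $a_i=\lambda_i-i$, $b_i=\lambda_i'-i$ of a partition $\lambda$ of $n$. Summing over its diagonal hooks gives
$$\alpha(\lambda)=\sum_i\Big[(i-1)n_i+\binom{a_i+1}2\Big],\qquad\alpha(\lambda')=\sum_i\Big[(i-1)n_i+\binom{b_i+1}2\Big].$$
In particular $\det g_0=p^{\alpha(\lambda)-\alpha(\lambda')}$.

*Step 2: the stabiliser.* The centraliser $\mathfrak z$ of $X$ is graded. It has a basis consisting of the maps $V_i\to V_l$ determined by
$$e_{i,-b_i}\mapsto e_{l,a_l-r},\qquad0\le r<\min(n_i,n_l).$$
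Such a map has degree $a_l+b_i-r$. These degrees are positive, except for the projections onto the blocks, which have degree zero. Pairing $(i,l)$ with $(l,i)$ shows that the degrees add up to
$$\tfrac12\sum_{i,l}\big(n_in_l-\min(n_i,n_l)\big)=\nu-\sum_i(i-1)n_i.$$

The image of the graded map $Y\mapsto vY$ on $\mathfrak z$ is spanned by the $e_{i,r}$ with $r\ge0$. Their degrees add up to $\sum\binom{a_i+1}2$. The kernel $\mathfrak h$ contains no non-zero combination of the projections. Hence $\mathfrak h$ is positively graded, and its degrees add up to $\nu-\alpha(\lambda)$. The stabiliser of $(X,v)$ is the unipotent group $1+\mathfrak h$.

*Step 3: the eigenvalue.* On this orbit, the forms satisfying (9) are therefore the multiples of
$$\varphi\mapsto\int_{(1+\mathfrak h)\backslash G}\varphi((X,v)g)\,|\det g|^s\,dg.$$
Multiplying the matrix coordinate by $p$ sends $(X,v)g$ to $(X,v)g_0g$. Up to a right translation this is the map $g\mapsto g_0gg_0^{-1}$. Its derivative on $M_n/\mathfrak h$ is $p^{-r}$ in degree $r$. The degrees of $M_n$ add up to zero, so the invariant measure is multiplied by $p^{-(\nu-\alpha(\lambda))}$.

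The factor $|\det g|^s$ is multiplied by $p^{-s(\alpha(\lambda)-\alpha(\lambda'))}$. Thus $\nabla$ acts on this form by $p^{-\kappa_\lambda(s)}$.

*Step 4: filtration.* Filter $\mathcal X$ by open invariant subsets, adding one orbit at a time. This gives a $\nabla$-stable filtration of $C_c^\infty(\mathcal X)$ whose quotients are the spaces $C_c^\infty(\mathcal O)$ of the orbits [BZ, §1]. The space of forms satisfying (9) inherits a filtration. Each of its quotients embeds in the corresponding space of forms on one orbit. Steps 1 and 3 now prove the claim. ∎

## 6. Proofs of Theorems 1 and 2

Take $F$ from Lemma 8 and put $J_i(s)=J_s(\nabla^iF,\Phi^0)$ for $i\ge0$. Proposition 6 and Lemmas 5, 8 and 9 give, for $q^{1/n}\ge Bpm$,
$$\xi(s)\mathcal M_q(s)=\rho\,T^dC^{(1-s)/2}J_{k+t}(s),\qquad\rho=r_0^{-1}\prod_{i=2}^n(1-p^{-i})\asymp1.\tag{10}$$

The partitions $(1^n)$ and $(n)$ give the roots $x_+=p^{-\nu(1-s)}$ and $x_-=p^{-\nu s}$ of the recurrence. Collect the other roots in
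$$Q_s(x)=\prod_{\lambda\ne(n),(1^n)}\big(x-p^{-\kappa_\lambda(s)}\big).$$
Transposing partitions shows that $Q_s=Q_{1-s}$.

Write $C=C_0p^{2\nu k}$, and define $u(s)$ by
$$\xi(s)\mathcal D(s)=\rho\,T^dC_0^{(1-s)/2}x_+^t\,u(s).$$
Put $J_i^\flat(s)=J_i(s)-u(s)x_+^i-u(1-s)x_-^i$ for $0<\sigma<1$. Then (10) becomes
$$\xi(s)\mathcal E_q(s)=\rho\,T^dC^{(1-s)/2}J^\flat_{k+t}(s).\tag{11}$$

**Lemma 11.** *We have $Q_s(S)J^\flat=0$.*

*Proof.* By Proposition 10,
$$(S-x_-)Q_s(S)\big(J_i-u(s)x_+^i\big)=w(s)\,x_+^i$$
for some function $w$ that is meromorphic in $\sigma>0$. For large real $s$, Proposition 7 and (10) give $J_i-u(s)x_+^i=o(x_+^i)$ as $i\to\infty$. So $w$ vanishes there, and hence identically. This shows that $(S-x_-)Q_s(S)J^\flat=0$.

By Proposition 6, $J_i(s)=J_i(1-s)$ for large $i$. Both sides satisfy the same recurrence, whose roots are non-zero, so the equality holds for all $i\geq0$. Replacing $s$ by $1-s$ now gives $(S-x_+)Q_s(S)J^\flat=0$. Subtract the two relations and divide by $x_+-x_-\not\equiv0$. ∎

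**Proof of Theorem 2.** In the stated range, (11) shows that $J^\flat_{k+t}$ is holomorphic at $\frac12$. Solve the recurrence of Lemma 11 there. Since $\kappa_\lambda(\frac12)=\frac12(\nu+\eta(\lambda))$ and $C^{1/4}=C_0^{1/4}p^{\nu k/2}$, we obtain the stated form. The positivity of the exponents is proved next. ∎

**Proof of Theorem 1.** The number $\eta(\lambda)$ counts pairs of boxes of $\lambda$ that share neither a row nor a column. Any $\lambda\ne(n),(1^n)$ is built from $(2,1)$ by adding boxes, and each added box creates at least one such pair. Hence $\eta(\lambda)\ge n-2$. For $\sigma\ge\frac12-O(\varepsilon)$ it follows that
$$\Re\kappa_\lambda(s)-\nu(1-\sigma)=\sigma\eta(\lambda)+(2\sigma-1)\alpha(\lambda)\ge\tfrac{n-2}2-O(\varepsilon).\tag{12}$$

Cover the given compact set by finitely many discs of radius at most $\varepsilon$, on whose closures $\xi\mathcal E_q$ is holomorphic. Choose their boundary circles to avoid the point $\frac12$ and the zeros of $\hat z$. Since $\ell_0\in\{2,3\}$, the discs can be chosen independently of $q,T,\mathbf m$.

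Let $s$ lie on one of these circles, and put $D_0=\deg Q_s$. By (1) and $p^t\le T$, both $u(s)$ and $u(1-s)$ are $O((pm)^A)$. By Lemma 9, so is $J_i(s)$ for $i<D_0$. Lemma 11 therefore gives
$$\sum_{i\ge0}J_i^\flat(s)\,y^i=\frac{P(y)}{\prod_{\lambda\ne(n),(1^n)}(1-p^{-\kappa_\lambda(s)}y)},$$
where $\deg P<D_0$ and the coefficients of $P$ are $O((pm)^A)$. Expanding the geometric series and using (12), we get
$$J_i^\flat(s)\ll(pm)^A(i+1)^{D_0}\,p^{-i\left(\nu(1-\sigma)+\frac{n-2}2-O(\varepsilon)\right)}.$$

Insert this in (11), with $i=k+t$ and $p^{-3}q^{1/n}T\le p^{k+t}\le q^{1/n}T$. This proves the required bound on the circles. The maximum principle gives it inside the discs, after renaming $\varepsilon$.

The formula at the centre follows from $\zeta(2s)=(2s-1)^{-1}+\gamma_0+O(s-\frac12)$. ∎

**Remark.** The secondary terms cannot all vanish as functions of $s$, because $\mathcal D(s)$ generally has poles at $s=1/i$ for $3\le i\le n$, while $\xi\mathcal M_q$ does not. This also gives a check on our exponents. If all columns of $\lambda$ except possibly the last have length $i-1$, then $\kappa_\lambda(1/i)=\nu(1-1/i)$. This is exactly the coincidence of roots needed for the pole at $1/i$ to cancel.

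## 7. Proof of Theorem 3

Take $m=1$. For $0<\Re s_0<1$, put
$$\Omega_{s_0}(\mu)=\prod_{a\ne b}(s_0+\mu_a-\mu_b).$$
Since $|\Re(\mu_a-\mu_b)|<1$ on the cuspidal spectrum, $L_\infty(s,\mu_\pi)$ is holomorphic at $s_0$ unless $\Omega_{s_0}(\mu_\pi)=0$. So if the weight is divisible by $\Omega_{s_0}$, every $\pi$ with $L(s_0,\pi,\mathrm{Ad})=0$ contributes a term that vanishes at $s_0$. Note also that $\Omega_{1/2}>0$ on $\Re\mu=0$.

For (a) and (b), fix a non-zero symmetric Paley–Wiener function $h_0$ that is non-negative on $\Re\mu=0$.

**(a)** Use the weight $h_0(\mu/T)\,T^{-2\nu}\Omega_{1/2}(\mu)$. It is a linear combination, with bounded coefficients, of finitely many weights $h(\mu/T)$ with $h$ fixed. So Theorem 1 applies once $p^{(c-n)/n}$ exceeds a constant. This excludes only finitely many $q$.

Fix any other admissible $q$. For $\Re\mu=0$, Stirling's formula gives
$$\frac{L_\infty(\frac12,\mu)}{L_\infty(1,\mu)}\asymp\prod_{a<b}(1+|\mu_a-\mu_b|)^{-1/2},\qquad\frac{L_\infty'}{L_\infty}(\tfrac12,\mu)=\sum_{a<b}\log(2+|\mu_a-\mu_b|)+O(1),$$
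and the first ratio is positive. Hence $|\mathcal M_q(\frac12)|\gg T^{d-\nu/2}\log T$ as $T\to\infty$. If only finitely many central values were non-zero, $\mathcal M_q(\frac12)$ would remain bounded.

**(b)** Take $T=1$ and $h=h_0\Omega_{1/2}$. Theorem 1 gives $|\mathcal M_q(\frac12)|\gg\log q$. The weight $h(\mu_\pi)L_\infty(\frac12,\mu_\pi)/L_\infty(1,\mu_\pi)$ decays faster than any power of $1+|\mu_\pi|$. The convexity bound, which is unconditional by Li's theorem [Li], states that
$$L(\tfrac12,\pi\times\tilde\pi)\ll C^{1/4+\varepsilon}(1+|\mu_\pi|)^A.$$
Applying it to each non-zero term proves (b).

**(c)** We may assume $s_0\ne\frac12$. Choose $s_1\in\{s_0,1-s_0\}$ with $\Re s_1\ge\frac12$. Take $T=1$ and $h=h_1\Omega_{s_0}$, with $h_1$ chosen so that $H(s_1)\ne0$. This is possible because symmetric Paley–Wiener functions are dense among symmetric Schwartz functions. Since $\zeta$ has no zeros in $\Re s\ge1$, we have $\mathcal D(s_1)\ne0$.

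Suppose that (c) fails, and fix $p$. The series for $\xi\mathcal M_q$ converges locally uniformly. So for all large $c$, the function $\mathcal M_q$ is holomorphic at $s_0$ and vanishes there. By the functional equation the same holds at $s_1$.

On a sufficiently small circle about $s_1$, Theorem 1 gives $\mathcal E_q\to0$ as $c\to\infty$. For points to the left of the critical line, we use the symmetry of $C^{s/2}\mathcal E_q(s)$ under $s\mapsto1-s$.

If $\Re s_1>\frac12$, then $\mathcal M_q-\mathcal D\to0$ on the circle, and hence at $s_1$. This contradicts $\mathcal D(s_1)\ne0$.

If $\Re s_1=\frac12$, the maximum principle gives
$$\mathcal D(s_1)+C^{1/2-s_1}\mathcal D(1-s_1)\to0.$$
Comparing $c$ with $c+n$ forces $p^{2\nu(1/2-s_1)}=1$. Since $s_1\ne\frac12$, this cannot hold for both $p=2$ and $p=3$. ∎
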